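# Directed Sparsest Cut within $O(\sqrt{\log n})$ from Polylogarithmically Many Max-Flows

Claude

*Autonomous unpublished manuscript*

**Abstract**

We give an $O(\sqrt{\log n})$-approximation algorithm for the sparsest cut of a directed graph that makes $\log^{3/2+o(1)}n$ single-commodity max-flow computations and spends $\tilde O(m)+n^{1+o(1)}$ further time. The fastest earlier algorithms with this ratio make $n^{\Omega(1)}$ max-flow computations. For unweighted undirected or Eulerian graphs we reach the same ratio in $\tilde O(m)$ time.

## 1 Introduction

Let $G=(V,E)$ be a directed graph with $n$ vertices, $m$ arcs and polynomially bounded integer capacities. Let $\mathrm{out}(S)$ be the capacity leaving $S\subset V$. The Directed Sparsest Cut problem (DSC) asks for a cut minimizing the *expansion* $\mathrm{out}(S)/\min\{|S|,|\bar S|\}$. Louis [12] approximated it within $O(\log^2n)$ using $O(\log^2 n)$ max-flows, and asked whether $O(\sqrt{\log n})$ can be reached in max-flow time. We reach that ratio with fewer max-flows than [12], plus almost-linear additional time.

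**The Cut-Matching Game framework.** In the game of Khandekar, Rao and Vazirani [8], a CutPlayer names bisections and a MatchingPlayer routes matchings across them. A failed routing exposes a sparse cut. Otherwise the matchings accumulate into an expander embedded in $G$, which bounds the expansion of $G$ from below.

**Related Work.** The best known polynomial-time ratio is $O(\sqrt{\log n})$, due to Arora, Rao and Vazirani [3] for undirected graphs and to Agarwal et al. [1] for directed graphs. For undirected graphs, polylogarithmically many flows give $O(\log n)$ [2, 13]. Spalding-Jamieson [19] recently improved this to $O(\log n/\log\log n)$, which is optimal when the union of the matchings is judged by its spectral gap [16].

Sherman [16] obtained the ratio $O(\sqrt{(\log n)/\varepsilon})$ with $\tilde O(n^{\varepsilon})$ flows. Kolmogorov [9] simplified and parallelized that algorithm. Lau, Tung and Wang [11] extended the trade-off to directed graphs and gave a directed game with ratio $O(\log n)$. Kolmogorov and Spalding-Jamieson [10] extended it to balanced vertex separators. Along this trade-off, ratio $O(\sqrt{\log n})$ costs time $m^{1+\varepsilon}$ for a fixed $\varepsilon>0$, and polylogarithmically many flows give only $O(\log n/\sqrt{\log\log n})$.

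**This work.** We remove the trade-off. Theorem 3.1 treats all directed graphs, and Theorem 3.3 gives near-linear time for unweighted undirected and Eulerian graphs.

The argument of [3] starts from matchings $M_u$, one for each direction $u$, whose pairs are short but make progress along $u$. It must join about $\sqrt{\log n}$ such pairs into a path with distant ends. Sherman uses the same directions for all paths, and only an $n^{-\varepsilon}$ fraction of the paths survive. We give each path its own velocity $u$ and move it along $M_u$. The velocity changes slowly, in such a way that the position stays uniform and the velocity stays Gaussian. No path is lost.

The price is that every path needs different matchings. In an undirected graph flows can be combined linearly, so $O(\log n)$ flows supply all directions. In a directed graph we instead find a scale at which the embedded vertices have few near neighbors, and compute substitute matchings locally from the geometry.

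Several ingredients are borrowed. Matching covers come from [3], the matrix potential from [2], and the use of violating paths from [2, 9, 11]. Lemma 4.4 is a variant of Sherman's chaining theorem [16]. The bisection by norm appears in [19], which also applies Gaussian shifts along a chain of matchings. Our process is in the spirit of Hamiltonian Monte Carlo and lifted Markov chains [6, 7], and its velocity update discretizes the Maurey–Pisier rotation argument [15].

## 2 Review of the Cut-Matching Game framework

We assume that $G$ is strongly connected and that $n$ is even and larger than an absolute constant. (Attaching a twin of one vertex, with capacity equal to that of all of $G$, changes the optimum by at most a factor 2.) Real arithmetic and Gaussian sampling have unit cost. We write $\gamma$ for the standard Gaussian measure on $\mathbb R^d$, and "whp" for probability $1-n^{-\Omega(1)}$.

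**Certifying expansion.** For a nonnegative $V\times V$ matrix $P$, let $L_P=\sum_{x,y}P(x,y)(e_x-e_y)(e_x-e_y)^T$. The *degree* of a vertex is its row sum plus its column sum, so $\|L_P\|$ is at most twice the largest degree. The algorithm maintains a symmetric matrix $A$ with $A\mathbf 1=0$ and embeds the vertices using the following standard fact.

**Fact 2.1** ([2]). *Let $\Pi$ be the projection onto $\mathbf 1^\perp$ and $Z=\Pi e^{-A}/\mathrm{tr}(\Pi e^{-A})$. In time $\tilde O((1+\|A\|)(n+\mathrm{nnz}\,A))$ one can compute vectors $v_x\in\mathbb R^d$, $d=\Theta(\log n)$, with $\sum_x v_x=0$ and $\sum_x|v_x|^2=n$, such that whp, for all $x,y$,*
$$|v_x-v_y|^2/1.1-n^{-3}\le n\,(e_x-e_y)^TZ(e_x-e_y)\le1.1|v_x-v_y|^2+n^{-3}.$$

The vectors come from applying a Taylor polynomial for $e^{-A/2}$ to $d$ Gaussian vectors, then centering and rescaling. Distances between vertices always refer to these vectors.

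Put $\ell(P)=\frac1n\sum_{x,y}P(x,y)|v_x-v_y|^2$. A *move* is a pair $(P,Q)$ of nonnegative matrices with degrees at most $1/40$ such that $\ell(Q)\le\ell(P)/4$ and $\ell(P)\ge1/n$. Its *gain* is $\ell(P)$, and playing it adds $L_P-L_Q$ to $A$. The next lemma is proved in the Appendix.

**Lemma 2.2.** *Starting from $A=0$, once the total gain reaches $4\ln n$ we have $\mathbf 1_S^TA\mathbf 1_S\ge(\ln n)|S||\bar S|/n$ for all $S$.*

**The players.** A *matching* on a set $W$ is a nonnegative $W\times W$ matrix $M$ with row and column sums at most 1. Its *mass* $|M|$ is the sum of its entries. To *follow* $M$ from $x$ is to go to $y$ with probability $M(x,y)$, and to die with the remaining probability.

Given a bisection, MatchingPlayer returns either a cut of expansion less than $\alpha$, or a matching $D$ with all row and column sums 1 that is routable in $G$ with congestion $2/\alpha$. CutPlayer makes two kinds of moves.

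- A *matching move* is $(D/80,0)$.
- A *path move* is built from *violating* sequences $x_0,\dots,x_k$, those with $\sum_i|v_{x_i}-v_{x_{i-1}}|^2\le\frac14|v_{x_k}-v_{x_0}|^2$ and positive *span* $|v_{x_k}-v_{x_0}|$. Each sequence adds a common weight $\theta$ to its pair of ends in $P$ and to each of its steps in $Q$.

A cut that separates the ends of a sequence also separates one of its steps. So path moves satisfy
$$\mathbf 1_S^T(L_P-L_Q)\mathbf 1_S\le0\quad\text{for all }S.\tag{1}$$

> 1. Input $G$ and $\alpha$. Set $A=0$.
> 2. While the total gain is below $4\ln n$, compute the vectors of Fact 2.1 and run CutPlayer. If it returns a cut, output the cut and stop. Otherwise play its move.
> 3. Output the sum $H$ of the matchings $D$ used in matching moves.

*Figure 1: The game*

## 3 The Algorithm

Let $C,C'$ be the absolute constants of Lemma 4.4. Let $c_0>0$ be a small absolute constant, fixed in the proof of Lemma 4.5. Set
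$$\Delta=c_0/\sqrt d,\qquad\lambda=\lceil(\ln\ln\ln n)^{1/2}\rceil,\qquad N=\lceil n^{45/\lambda}\rceil,$$
$$t_j=\lambda^{6j},\qquad r_j=\sqrt{4Ct_j\Delta}\qquad(1\le j\le20\lambda).$$
The largest $t_j$ is $t_{\max}=(\log\log n)^{o(1)}$. Hence $\kappa:=\exp(-t_{\max}^4)$ is $(\log n)^{-o(1)}$, and $r_j$ and $t_j\sqrt\Delta$ are $o(1)$.

For $g\in\mathbb R^d$, let $S_g$ be the half of $V$ with the smallest values of $\langle g,v_x\rangle$. Call $g$ *decisive* if MatchingPlayer, on $S_g$, returns a cut or a matching with $\ell(D)\ge\Delta/400$. For decisive $g$ put $F_g=0$. Otherwise let $F_g$ be the restriction of $D$ to the pairs $(x,y)$ with
$$|v_y-v_x|^2\le\Delta\quad\text{and}\quad\langle g,v_y-v_x\rangle\ge1/4.$$
Put $M_g=(F_g+F_{-g}^T)/2$. We treat the max-flow routine as deterministic. For a randomized routine, read $F_g$ as an expectation in the analysis.

The routine $\mathrm{Collect}_{k,B}$ takes up to $n$ sequences of at most $k$ steps each. It keeps a sequence if it is violating and none of its vertices is visited more than $2(k+1)B$ times by the other sequences. It forms a path move from those kept, with $\theta=1/(240(k+1)B)$.

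The players are given in Figures 2 and 3. They yield the following results.

**Theorem 3.1.** *There is a randomized algorithm that, given a directed graph $G$ and $\alpha>0$, whp*

- *either outputs a cut of expansion less than $\alpha$,*
- *or shows that every cut has expansion $\Omega(\alpha/\sqrt{\log n})$, by embedding in $G$ a graph of expansion $\Omega(\log n)$ with congestion $O(\log^{3/2}n/\alpha)$.*

*Whp it makes $\log^{3/2+o(1)}n$ max-flow computations and uses $\tilde O(m)+n^{1+O(1/\sqrt{\log\log\log n})}$ further time.*

Binary search over powers of two takes $O(\log\log n)$ values of $\alpha$. Max-flow takes $m^{1+o(1)}$ time [4].

**Corollary 3.2.** *DSC has an $O(\sqrt{\log n})$-approximation algorithm that makes $\log^{3/2+o(1)}n$ max-flow computations and runs in total time $m^{1+o(1)}$.*

A second CutPlayer, described in Section 4.3, is faster on a smaller class of graphs.

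**Theorem 3.3.** *In unweighted undirected graphs and unweighted Eulerian digraphs, an $O(\sqrt{\log n})$-approximate sparsest cut can be found whp in expected time $\tilde O(m)$.*

> 1. Let $\rho$ be a median of the norms $|v_x|$. If $\sum_x(|v_x|-\rho)^2>n/100$, call MatchingPlayer on the bisection by norm, and return its cut or matching move.
> 2. Run Search (Lemma 4.5). If it finds a path move of gain at least $d^{-3}$, return it.
> 3. Repeat the following *trial*.
>    - (a) Draw $k$ uniformly from $\{1,\dots,t_{\max}^2\}$ and independent $u,z_1,\dots,z_k\sim\gamma$. Put $g_i=(u+z_i)/\sqrt2$.
>    - (b) Call MatchingPlayer on $S_g$ for every $g\in\{\pm g_1,\dots,\pm g_k\}$. If some $g$ is decisive, return its cut or matching move.
>    - (c) From each of $n$ independent uniform vertices, follow $M_{g_1},\dots,M_{g_k}$ in turn. Apply $\mathrm{Collect}_{k,k+1}$ to the surviving walks. Return the move if its gain is at least $\kappa\Delta$.

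*Figure 2: CutPlayer*

> 1. Given $(S,\bar S)$, divide all capacities by $\alpha$. Attach a source to $S$ and a sink to $\bar S$ by unit-capacity arcs, and compute a max-flow. Do the same with $S$ and $\bar S$ exchanged.
> 2. If either flow has value below $n/2$, return its minimum cut.
> 3. Otherwise decompose both flows into paths. Return $D$, where $D(x,y)$ is the amount sent from $x$ to $y$.

*Figure 3: MatchingPlayer (that of [12], with fractional matchings)*

## 4 Analysis

### 4.1 Analysis of the CutPlayer

Let $W$ be a finite set with vectors $v_x\in\mathbb R^d$. An *$(s,\delta,r)$-cover* on $W$ is a family of matchings $(M_u)_{u\in\mathbb R^d}$ such that

- $M_{-u}=M_u^T$ and $\mathbf E_{u\sim\gamma}|M_u|\ge\delta|W|$;
- every pair $(x,y)$ in the support of $M_u$ has *stretch* $\langle u,v_y-v_x\rangle\ge s$ and length $|v_y-v_x|\le r$.

**The particle.** Let $(M_u)$ be any matchings on $W$ for which the imbalance
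$$b(x,u)=\sum_yM_u(x,y)-\sum_yM_u(y,x)\in[-1,1]$$
is odd in $u$. Fix an integer $J\ge1$ and put $\eta=\pi/(2J)$. For $z\sim\gamma$ write $u^\vartheta=u\cos\vartheta+z\sin\vartheta$. The *particle* is the continuous-time Markov process $(x_\tau,u_\tau)$ on $W\times\mathbb R^d$ with two kinds of transitions.

- *Position.* At rate 1, follow $M_u$ from $x$, staying at $x$ instead of dying. An actual change of position is a *jump*.
- *Velocity.* At rate $2J$, draw $z\sim\gamma$ and a uniform $l\in\{1,\dots,J\}$. With probability $(1+b(x,u^{l\eta}))/2$, replace $u$ by $u^\eta$.

We always start the particle from $\mu=\text{uniform}\times\gamma$. For an $(s,\delta,r)$-cover we use
$$J=\lceil2d/\delta\rceil,\qquad h=\sqrt{2\ln(e/\delta)},\qquad R=s/(20h),\qquad T=\sqrt d/\delta.$$
Cut its trajectory into *segments*. A segment is completed by the first jump that takes the particle to distance at least $R$ from the segment's start, and the next segment begins there. A completed segment is *quick* if it has at most $\sqrt d/h$ jumps.

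Finally, let $\beta(x,\rho)$ count the vertices within distance $\rho$ of $x$. Call $x$ *$j$-good* if $\beta(x,4\lambda r_j)\le N\beta(x,r_j/(2\lambda))$.

We use five lemmas.

**Lemma 4.1.** *If Step 1 of Figure 2 does not apply and $\Pr_{g\sim\gamma}[g\text{ is decisive}]\le1/100$, then $(M_g)$ is a $(1/4,1/200,\sqrt\Delta)$-cover on $V$.*

**Lemma 4.2.** *The measure $\mu$ is stationary for the particle. The process $u_\tau-u_0-\int_0^\tau w(x_\sigma,u_\sigma)\,d\sigma$ is a martingale with second moment at most $4\eta d\tau$, for a drift $w$ satisfying*
$$|w(x,u)|\le2\eta|u|+\eta\sum_{l=1}^J\big|\mathbf E_z[z\,b(x,u^{l\eta})]\big|.\tag{2}$$
*For an $(s,\delta,r)$-cover with $\mathbf E|M_u|=\delta'|W|$, we have $\mathbf E_\mu|w|\le7\delta'h$.*

**Lemma 4.3.** *For an $(s,\delta,r)$-cover with $r\le R$ and $\delta\ge e^{-d/2}$, the particle completes a quick segment by time $T$ with probability at least $1/(2T^2)$.*

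**Lemma 4.4.** *There are absolute constants $C,C'\ge2$ with the following property. Let $(M_g)$ be a $(1/4,1/400,\sqrt\Delta)$-cover on $V$ whose pairs lie in $V'\subseteq V$. Let $t=t_j$ and $r=r_j$. Then one of the following holds.*

- *(a) For some $k\le Ct$, with $g_1,\dots,g_k$ drawn as in Figure 2, the walk from a uniform vertex along $M_{g_1},\dots,M_{g_k}$ survives and has span above $r$ with probability $e^{-O(t^3)}$.*
- *(b) There is a $(t/C',e^{-C't^2},r)$-cover on $V$ whose pairs lie in $V'$.*

**Lemma 4.5.** *There is a procedure Search that computes no flows and runs in time $n^{1+O(1/\lambda)}$. If for some $j$ there is a $(t_j/C',e^{-C't_j^2},r_j)$-cover on $V$ whose pairs join $j$-good vertices, then whp Search finds a path move of gain at least $d^{-3}$.*

We first show that these lemmas imply the main theorem.

*Proof of Theorem 3.1.* Suppose Step 1 applies. Every pair across the median has $|v_x-v_y|^2\ge(|v_x|-\rho)^2+(|v_y|-\rho)^2$, so a returned matching has $\ell(D)>1/100$.

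Now suppose Step 3 is reached. We claim that each trial succeeds with probability at least $\kappa$. This is clear if $g$ is decisive with probability above $1/100$, so assume that Lemma 4.1 applies.

Since $r_{j+1}=\lambda^3r_j$, the intervals $(r_j/(2\lambda),4\lambda r_j]$ are disjoint. In each interval where $x$ is not good, $\beta(x,\cdot)$ grows by a factor above $N$. So each vertex is not $j$-good for at most $\lambda/45$ values of $j$, and for some $j$ at most $n/900$ vertices are not $j$-good. Deleting the pairs at these vertices leaves a $(1/4,1/400,\sqrt\Delta)$-cover, to which we apply Lemma 4.4.

In case (b), Step 2 would whp have returned. So case (a) holds. A walk as in (a) is violating, because its squared step lengths sum to at most $Ct_j\Delta=r_j^2/4$. It visits each vertex at most $(k+1)/n$ times in expectation, because column sums are at most 1. By Lemma A.1, a trial succeeds with probability $e^{-O(t_{\max}^3)}\ge\kappa$, with gain $\Delta e^{-O(t_{\max}^3)}\ge\kappa\Delta$. This proves the claim.

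Every move has gain between $d^{-3}$ and 1. So there are $O(d^4)$ rounds, and $\|A\|$ is polylogarithmic. Each round that computes a flow has gain at least $\kappa\Delta$, so there are $O(\log n/(\kappa\Delta))$ such rounds. By a Chernoff bound there are whp $O(\log n/(\kappa^2\Delta))$ trials in all, each with at most $4t_{\max}^2$ max-flows. The total is $\log^{3/2+o(1)}n$. The remaining time is bounded by Fact 2.1, Lemma 4.5 and Section 4.2.

Suppose no cut is found. Each matching move has gain $\Omega(\Delta)$, so there are $O(\log^{3/2}n)$ of them, and $H$ embeds with congestion $O(\log^{3/2}n/\alpha)$. Since $H$ is Eulerian, (1) and Lemma 2.2 give
$$2H(S,\bar S)=\mathbf 1_S^TL_H\mathbf 1_S\ge80\cdot\mathbf 1_S^TA\mathbf 1_S\ge40\ln n\cdot\min\{|S|,|\bar S|\}.\qquad\square$$

*Proof of Lemma 4.1.* Let $x,y$ be independent uniform vertices and $\zeta=|v_x-v_y|$, so $\mathbf E\zeta^2=2$. The function $|v_x|-\rho$ has $L^2$ norm at most $0.1$. Hence $\rho\le1.1$, and $(\zeta-2.2)_+$ has $L^2$ norm at most $0.2$. Therefore
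$$(\sqrt2-0.2)^2\le\mathbf E\min\{\zeta,2.2\}^2\le1+3.84\Pr[\zeta\ge1].$$
So $\Pr[\zeta\ge1]\ge1/10$, and $\Pr[|\langle g,v_x-v_y\rangle|\ge1/2]\ge1/20$.

Let $\nu(g)$ count the vertices whose projection on $g$ is at least $1/4$ from the median. If two projections differ by $1/2$, one of the two vertices is counted. Thus
$$\mathbf E\,\nu(g)\ge n/40.\tag{3}$$
Every pair from $S_g$ to $\bar S_g$ that contains a counted vertex has stretch at least $1/4$. These pairs have mass at least $\nu(g)/2$ in $D$. If $g$ is not decisive, the pairs of squared length above $\Delta$ have mass at most $n/400$. So $\mathbf E|F_g|\ge n/80-n/200-n/400=n/200$. $\square$

*Proof of Lemma 4.2.* The rates are bounded, so it suffices to show that the generator applied to any bounded $f$ has $\mu$-mean zero. The position transitions contribute
$$\mathbf E_\mu\sum_yM_u(x,y)\big(f(y,u)-f(x,u)\big)=-\mathbf E_\mu[bf].$$
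Put $\Phi(\vartheta)=\mathbf E[b(x,u^\vartheta)f(x,u)]$. The pair $(u^\eta,u^{l\eta})$ has the same law as $(u,u^{(l-1)\eta})$. So the velocity transitions contribute
$$\sum_{l=1}^J\mathbf E\big[(1+b(x,u^{l\eta}))(f(x,u^\eta)-f(x,u))\big]=\sum_{l=1}^J\big(\Phi((l-1)\eta)-\Phi(l\eta)\big)=\Phi(0)-\Phi(\pi/2).$$
Here $\Phi(0)=\mathbf E_\mu[bf]$. Also $\Phi(\pi/2)=0$, since $u^{\pi/2}=z$ and $b$ is odd. The two contributions cancel.

The drift is $w=\sum_l\mathbf E_z[(1+b(x,u^{l\eta}))(u^\eta-u)]$. Writing $u^\eta-u=(\cos\eta-1)u+z\sin\eta$ gives (2). The second moment of the martingale grows at rate at most $2J\,\mathbf E|u^\eta-u|^2\le2J\eta^2d\le4\eta d$.

For any unit vector $e$, since $|b|\le1$,
$$\mathbf E_z[\langle e,z\rangle b]\le h\,\mathbf E_z|b|+\mathbf E(|\langle e,z\rangle|-h)_+\le h\,\mathbf E_z|b|+e^{-h^2/2}.$$
For a cover, $\mathbf E_\mu|b|\le2\delta'$, $e^{-h^2/2}\le\delta$ and $\eta\le\delta/d$. So (2) gives $\mathbf E_\mu|w|\le2\delta+\frac\pi2(2\delta'h+\delta)\le7\delta'h$. $\square$

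*Proof of Lemma 4.3.* Let $\mathbf E|M_u|=\delta'|W|$. The expected number of jumps by time $T$ is $\delta'T$. Let $y_\tau$ be the displacement from the start of the current segment, so $|y_\tau|<R$. Let $K$ be the number of completed segments. We track $\langle u_\tau,y_\tau\rangle$, which starts at 0 and ends with expectation at most $R\sqrt d$. It changes in three ways.

- Each jump increases it by at least $s=20Rh$.
- Velocity transitions change it in expectation by $\int_0^T\mathbf E\langle w,y_\tau\rangle\,d\tau\ge-7Rh\delta'T$.
- Resetting $y$ at the end of a segment decreases it by at most $2R|u|\le4R\sqrt d+2R(|u|-2\sqrt d)_+$.

Gaussian concentration gives $\mathbf E(|u|-2\sqrt d)_+\le e^{-d/2}\le\delta'$. Jumps occur at rate at most 1, so the last terms sum to at most $2R\delta'T$ in expectation. Using $\sqrt d\le\delta'T$ and $h\ge1$,
$$4R\sqrt d\;\mathbf EK\ge(20h-7h-2-1)R\delta'T\ge10Rh\delta'T.$$
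So $\mathbf EK\ge2.5\,h\delta'T/\sqrt d$. The expected number of segments with more than $\sqrt d/h$ jumps is at most $h\delta'T/\sqrt d$. Hence the number of quick segments has mean at least 1. It is at most a Poisson variable of mean $T$, so its second moment is at most $2T^2$. The claim follows by Cauchy–Schwarz. $\square$

*Proof of Lemma 4.4.* Define
$$M'_u(x,y)=\mathbf 1[\langle u,v_y-v_x\rangle\ge1/8]\cdot\mathbf E_zM_{(u+z)/\sqrt2}(x,y).$$
Given $g=(u+z)/\sqrt2$, the stretch along $u$ of a pair of $M_g$ is Gaussian with mean at least $1/(4\sqrt2)>1/8$. So $M'$ is a $(1/8,1/800,\sqrt\Delta)$-cover.

Run its particle for time $t$, realizing the position transitions as follows. At the $i$-th ring of the rate-1 clock, at time $\tau_i$, draw $g_i=(u_{\tau_i}+z_i)/\sqrt2$. Follow $M_{g_i}$ to get a proposal, and accept it if its stretch along $u_{\tau_i}$ is at least $1/8$.

The number of jumps has mean at least $t/800$ and second moment at most $2t^2$. By Paley–Zygmund it is at least $t/1600$ with probability at least $2p$, for an absolute constant $p>0$. By Lemma 4.2 and Doob's inequality, $\mathbf E\sup_{\tau\le t}|u_\tau-u_0|=O(t)$. So for a large absolute constant $C$, the following event $\mathcal E$ has probability at least $p$:

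- there are at least $t/1600$ jumps and at most $Ct$ rings;
- $|u_\tau-u_0|\le Ct$ for all $\tau\le t$.

On $\mathcal E$, each jump has stretch at least $1/8-Ct\sqrt\Delta\ge1/10$ along $u_0$. So the total displacement $y=v_{x_t}-v_{x_0}$ has $\langle u_0,y\rangle\ge t/16000$.

*Case 1: $\Pr[\mathcal E,\ |y|>r]\ge p/2$.* Write $g_i=(u_0+\xi_i+z_i)/\sqrt2$ with $\xi_i=u_{\tau_i}-u_0$. Modify the process by setting $\xi_i=0$ whenever $i>Ct$ or $|\xi_i|>Ct$. This changes nothing on $\mathcal E$.

Let $\Pr_0$ be the law of the process with all $\xi_i=0$. Each $\xi_i$ is determined by the past. So the likelihood ratio of the modified process to $\Pr_0$ has second moment at most $\exp(Ct\cdot C^2t^2)$. By Cauchy–Schwarz,
$$\Pr\nolimits_0[\mathcal E,\ |y|>r]\ge(p/2)^2e^{-C^3t^3}.$$
Under $\Pr_0$ the $g_i$ are distributed as in Figure 2, independently of $x_0$. The proposals can be drawn in advance for every ring and vertex. The rings at which jumps occur form one of at most $2^{Ct}$ sets $I$. If the jumps occur exactly at $I$, the trajectory is the walk along $(M_{g_i})_{i\in I}$. The likeliest $I$ gives (a).

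*Case 2: $\Pr[\mathcal E,\ |y|\le r]\ge p/2$.* Draw a fresh $z\sim\gamma$, and put $g=(u_0+z)/\sqrt2$ and $\xi=u_0-u_t$. Let $\mathcal F$ be the event that
$$\mathcal E\text{ holds},\qquad|y|\le r,\qquad\langle z,\xi\rangle\le|\xi|,\qquad\langle z,y\rangle\ge-t/32000.$$
Since $r=o(1)$, we have $\Pr[\mathcal F]\ge p/4$. On $\mathcal F$ we have $\langle g,y\rangle\ge t/50000$.

The pair $(x_0,g)$ has law $\mu$. Also $g=(u_t+z+\xi)/\sqrt2$. Given the trajectory, the density of $z+\xi$ relative to $\gamma$ is $\exp(\langle z,\xi\rangle+|\xi|^2/2)$, which is at most $e^{C^2t^2}$ on $\mathcal F$. Since $(x_t,u_t)$ has law $\mu$, the law of $(x_t,g)$ restricted to $\mathcal F$ is at most $e^{C^2t^2}\mu$. Therefore
$$M''_g(x,x')=n\,e^{-C^2t^2}\Pr[\mathcal F,\ x_0=x,\ x_t=x'\mid g]$$
is a matching for almost every $g$. Its pairs lie in $V'$, and its expected mass is at least $(p/4)e^{-C^2t^2}n$. Averaging $M''_g$ with $(M''_{-g})^T$ gives (b) for a large $C'$. $\square$

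*Proof of Lemma 4.5.* Lemma A.2 provides, for each $\rho$, a family $\mathcal P(\rho)$ of $N$ partitions of $V$. Their cells have diameter at most $\lambda\rho$, and any two vertices within distance $\rho$ share a cell in one of them.

Search tries every $j$ and every $i\in\{0,\dots,\lambda\}$. Write
$$t=t_j,\qquad r=r_j,\qquad s=t/C',\qquad\delta=e^{-2C't^2}=d^{-o(1)},\qquad q=N^{\max\{i-2,0\}}.$$

*The procedure.* Visit the cells of $\mathcal P(r/\lambda)$ in turn. In each cell, form as many groups of exactly $q$ still ungrouped vertices as possible. Let $W$ be the set of groups, and skip this choice of $(j,i)$ if $W$ is empty. Each group has diameter at most $r$. Give it the vector of one member, its *leader*.

Join two groups if their leaders are within distance $3r$ and share a cell of $\mathcal P(3r)$ that holds at most $N^5$ leaders. The resulting graph $\Gamma$ has degree at most $N^6$.

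For a direction $u$, let $\Gamma_u$ be the set of ordered adjacent pairs with stretch at least $s/2$. Scan them in uniformly random order, and keep a pair unless it shares its tail, or its head, with a pair already kept. Let $M^W_u$ be the expectation of this maximal matching. Then $M^W_{-u}=(M^W_u)^T$.

Run the particle of $M^W$ for time $T$, with the parameters $J,h,R,T$ of an $(s/2,\delta,3r)$-cover. Take its first quick segment, if there is one, and replace each visited group by a uniformly random member. Draw $n$ independent such samples and apply $\mathrm{Collect}_{\lfloor\sqrt d\rfloor,\,T/\delta}$. Repeat this experiment $d^4$ times.

*$M^W$ is a cover.* Take the $j$ and the cover in the hypothesis, and write $\beta(x)=\beta(x,r/(2\lambda))$. Choose $i$ so that the pairs with $N^i\le\min\{\beta(x),\beta(y)\}<N^{i+1}$ carry at least a $1/(\lambda+1)$ fraction of the expected mass. Discard the other pairs. Both ends of a pair are good and within distance $r$, so both have $\beta<N^{i+2}$.

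If $q=1$, every vertex is grouped. Otherwise, each cell contains fewer than $q$ vertices of the ungrouped set $U$. A ball of radius $r/(2\lambda)$ then contains at most $Nq$ vertices of $U$, since they all share a cell with any fixed one of them. Double counting gives $\sum_{x\in U}\beta(x)\le nNq$. So at most $n/N$ ungrouped vertices have $\beta\ge N^i$. Discard their pairs, losing mass at most $2n/N$.

Also discard, for each $u$, the pairs at any vertex whose projection on $u$ differs from its leader's by more than $s/4$. The expected loss is at most $4n\exp(-s^2/(32r^2))$. Since $r=o(1)$ and $t\ge\lambda^6$, expected mass at least $2\delta n$ remains.

Let $(x,y)$ be a remaining pair. The two leaders are within distance $3r$, so they share a cell of $\mathcal P(3r)$. Every group led from that cell lies within distance $4\lambda r$ of $x$. As $x$ is good, there are at most $N\beta(x)/q\le N^5$ such groups. So the two groups form a pair of $\Gamma_u$.

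Summing over groups and dividing by $q$ gives a matching supported on $\Gamma_u$ with expected mass at least $2\delta n/q$. In particular $q|W|\ge2\delta n$. The tails and heads of a maximal matching cover all pairs of $\Gamma_u$, so it has at least half the mass of any matching on $\Gamma_u$. Hence $M^W$ is an $(s/2,\delta,3r)$-cover.

*The samples are violating.* Here $h=\Theta(t)$, so $R=s/(40h)$ is bounded below by an absolute constant, and $3r\le R$. By Lemma 4.3, a quick segment exists with probability at least $\delta^2/(2d)$. After the replacement, its span is at least $R-2r\ge R/2$ and its steps have length at most $5r$. Their squared lengths sum to at most
$$25r^2\sqrt d/h=100\,C\,c_0\,t/h=O(c_0).$$
We fix $c_0$ so that this is at most $R^2/16$. The sample is then violating.

By stationarity, a sample visits each vertex at most $(1+T)/(q|W|)\le T/(\delta n)$ times in expectation. By Lemma A.1, an experiment yields gain $\Omega(\delta^4/d^2)\ge d^{-3}$ with probability at least $\delta^2/(8d)\ge2d^{-2}$.

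*Running time.* Building $W$ and $\Gamma$ takes time $nN^{O(1)}$. A sample has polylogarithmically many transitions in expectation. Each needs only the pairs at the current group in one fresh random maximal matching. For a velocity transition, the group's imbalance in that matching is an unbiased substitute for $b$.

Yoshida, Yamamoto and Ito [20] prove the following. In a graph with $n'$ vertices and $m'$ edges, the recursive test for membership in the random greedy maximal independent set makes at most $1+m'/n'$ calls in expectation, from a uniformly random vertex. Apply this to the conflict graph on $\Gamma_u$, which has degree at most $2N^6$, drawing the random order lazily. For every $u$, a uniformly random group can then be served in expected time $N^{O(1)}$.

By Lemma 4.2, the current group is uniform and independent of the queried direction. So an experiment takes expected time $nN^{O(1)}$, for every $(j,i)$. Abandon an experiment that exceeds $d^3$ times this bound. Its success probability remains at least $d^{-2}$, so whp one of the $d^4$ experiments succeeds. $\square$

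### 4.2 Analysis of MatchingPlayer

If both flows have value $n/2$, then $D$ has all row and column sums 1 and is routed with congestion $2/\alpha$. Dynamic trees [18] compute $D$, with $O(m)$ nonzero entries, in time $\tilde O(m)$. The other case is the argument of [8, 12].

**Lemma 4.6.** *A cut returned by MatchingPlayer has expansion less than $\alpha$.*

*Proof.* By symmetry, suppose the flow from $S$ to $\bar S$ fails. Let $U\subseteq V$ be the source side of the minimum cut. Then
$$\mathrm{out}(U)/\alpha+|S\setminus U|+|\bar S\cap U|<n/2.$$
So $\mathrm{out}(U)/\alpha$ is less than both $|S\cap U|$ and $|\bar S\setminus U|$. $\square$

### 4.3 Undirected and Eulerian graphs

*Proof of Theorem 3.3.* In an Eulerian digraph, $\mathrm{out}(S)$ is half the number $e(S)$ of edges across $S$ in the underlying undirected graph. So we may assume that $G$ is undirected.

For a set $X\subseteq V$ of an even number $n'$ of *terminals*, put $m_X(S)=\min\{|S\cap X|,|X\setminus S|\}$. By Lemma A.3 and binary search, it suffices to solve the following problem for $\alpha\ge1/10$ in expected time $\tilde O(m)$. Either find a cut with $e(S)<\alpha\,m_X(S)$, or conclude that $e(S)=\Omega(\alpha/\sqrt d)\,m_X(S)$ for all $S$.

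We play the game on $X$, still with $d=\Theta(\log n)$ and target gain $4\ln n$. Fact 2.1, Lemma 2.2 and (3) hold with $n'$ in place of the number of vertices.

Given demands $b$ summing to zero, the algorithm of Sherman and Peng [17, 14] finds whp, in time $\tilde O(m)$, a flow $f$ with net outflows $b$ and a cut $S$ with $\|f\|_\infty\le2|b(S)|/e(S)$. For $b=\pm1$ on a bisection of $X$ we have $|b(S)|\le m_X(S)$. So either we are done, or $\|f\|_\infty\le2/\alpha$. Step 1 of Figure 2 is unchanged and gives constant gain. The other steps are replaced as follows.

*Flows for all directions.* Draw $I=\Theta(\log n)$ Gaussian vectors $g_i$, with $I\ge d$. Route by a flow $f_i$ the demand $b_i$ that is $+1$ on $S_{g_i}$ and $-1$ on the other terminals. For vertices $x$ and oriented edges $e$, put
$$a_x=\frac1I\sum_ib_i(x)g_i,\qquad a_e=\frac1I\sum_if_i(e)g_i.$$
Whp the matrix with columns $g_i$ has norm at most $3\sqrt I$, so $|a_x|\le3$ and $|a_e|\le6/\alpha$. By (3) and a Chernoff bound, whp
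$$-\sum_x\langle a_x,v_x\rangle\ge\frac1I\sum_i\frac{\nu(g_i)}4\ge\frac{n'}{320}.$$
Redraw if any of these bounds fails. For every $u$, the flow $f_u(e)=\langle a_e,u\rangle$ has net outflow $\langle a_x,u\rangle$ at $x$.

Consider the walk that, at a vertex $x$, takes an edge or stops with probabilities proportional to the flow leaving on that edge and to $\langle a_x,u\rangle_-$. Start mass $\langle a_x,u\rangle_+$ at each $x$. The expected visits form the least nonnegative solution of the traffic equations, and the throughputs of $f_u$ are a solution. So the visits are at most the throughputs, and each edge carries mass at most $|f_u(e)|$. All walks therefore stop, and the mass stopping at $y$ is exactly $\langle a_y,u\rangle_-$.

Let $\Lambda=6\sqrt d$. If $|u|\le2\sqrt d$, let $M_u(x,y)$ be the mass going from $x$ to $y$, divided by $\Lambda$. Otherwise let $M_u=0$. These are matchings on $X$, with odd imbalance
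$$b(x,u)=\langle a_x,u\rangle\,\mathbf 1[|u|\le2\sqrt d]/\Lambda.$$

*The particle travels far.* Run the particle of $M$ with $J=\lceil2\Lambda\sqrt d\rceil$ for time $T=\Lambda\sqrt d$. Since $|\mathbf E_z[zb]|\le(\mathbf E_zb^2)^{1/2}$, inequality (2) gives $\|w\|_{L^2(\mu)}\le7/\Lambda$. Jumps accumulate stretch at expected rate
$$-\mathbf E_\mu[b(x,u)\langle u,v_x\rangle]\ge\frac1{640\Lambda},$$
because $\mathbf E[|u|^2\mathbf 1[|u|\le2\sqrt d]]\ge d/2$. Track $\langle u_\tau,y_\tau\rangle$ with $y_\tau=v_{x_\tau}-v_{x_0}$, as in Lemma 4.3 but without resets. By Cauchy–Schwarz,
$$\frac{\sqrt d}{640}\le\sqrt d\,\|y_T\|_{L^2}+\frac7\Lambda\int_0^T\|y_\tau\|_{L^2}\,d\tau.$$
Let $\tau^*$ equal $T$ with probability $1/8$, and otherwise be uniform in $[0,T]$. Then $\mathbf E|y_{\tau^*}|^2\ge c_1:=5120^{-2}$.

So $D(x,y)=n'\Pr[x_0=x,\ x_{\tau^*}=y]$ is doubly stochastic with $\ell(D)\ge c_1$. The trajectories route it with congestion at most $\max_e T\,\mathbf E|f_u(e)|/\Lambda\le6\sqrt d/\alpha$. Hence $\mathbf 1_S^TL_D\mathbf 1_S\le6\sqrt d\,e(S)/\alpha$. The matchings of Step 1 also satisfy this bound.

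*The move.* Fix a constant $\epsilon\le c_1/2$, and let $\hat D$ be the empirical estimate of $D$ from $O_\epsilon(n'\log n)$ particles. By the scalar and matrix Chernoff bounds, whp $\hat D$ has degrees at most 4 and $\|L_{\hat D}-L_D\|\le\epsilon$. We play $(\hat D/160,0)$, which has gain at least $c_1/320$.

The game therefore ends within $C_1\ln n$ rounds, where $C_1$ does not depend on $\epsilon$. With $\omega=|S\cap X||X\setminus S|/n'\ge m_X(S)/2$, Lemma 2.2 gives
$$\omega\le C_1\big(6\sqrt d\,e(S)/\alpha+\epsilon\,\omega\big).$$
Taking $\epsilon\le1/(2C_1)$ gives the required lower bound on $e(S)$.

*Running time.* We sample a step of the walk at $x$ by rejection. Propose an incident edge $e$, oriented away from $x$, or propose to stop, with probabilities proportional to $|a_e|$ and $|a_x|$. Accept with probability $\langle a_e,u\rangle_+/(|a_e||u|)$ or $\langle a_x,u\rangle_-/(|a_x||u|)$, respectively.

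Visits are bounded by throughputs. So the whole starting mass generates at most $|u|(\sum_x|a_x|+2\sum_e|a_e|)=O(m|u|)$ proposals in expectation. By stationarity, one particle makes $O(m/n')$ proposals per unit time, each costing $\tilde O(1)$. Velocity transitions cost $\tilde O(1)$ per particle. A round thus takes expected time $\tilde O(m)$. $\square$

## 5 Conclusions

Polylogarithmically many max-flows suffice to match the best known approximation ratio for DSC. Our first CutPlayer discards some matchings and relies on the flow routine answering from a fixed distribution, so we do not claim it as a strategy against an adaptive opponent.

The exponent $o(1)$ in the additional time of Theorem 3.1 decays very slowly. It remains open whether that time can be reduced to $\tilde O(m)$ for all directed graphs, and whether Theorem 3.3 extends to arbitrary capacities.

## A Appendix

*Proof of Lemma 2.2.* Work on $\mathbf 1^\perp$ and let $Y=L_P-L_Q$. Both Laplacians have norm at most $1/20$. So $e^{-Y}\preceq I-Y+Y^2$ and $Y^2\preceq2L_P^2+2L_Q^2\preceq(L_P+L_Q)/10$. By Golden–Thompson and Fact 2.1,
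$$\frac{\mathrm{tr}\,e^{-A-Y}}{\mathrm{tr}\,e^{-A}}\le1-0.9\,\mathrm{tr}(ZL_P)+1.1\,\mathrm{tr}(ZL_Q)\le1-\Big(\frac{0.9}{1.1}-\frac{1.21}4\Big)\ell(P)+n^{-3}\le e^{-\ell(P)/2}.$$
The trace starts below $n$, so it ends below $1/n$. Every eigenvalue of $A$ on $\mathbf 1^\perp$ is then at least $\ln n$. $\square$

**Lemma A.1.** *Consider $n$ random sequences, possibly empty, of at most $k$ steps. Suppose that, conditioned on some auxiliary randomness, they are independent and each visits every vertex at most $B/n$ times in expectation, where $B\ge1$. Suppose each is violating with span at least $R$ with overall probability at least $p$. Then with probability at least $p/4$, $\mathrm{Collect}_{k,B}$ has gain $\Omega(pR^2/(kB))$.*

*Proof.* The kept sequences visit a vertex at most $3(k+1)B$ times, so all degrees are at most $1/40$. By Markov's inequality and a union bound over its vertices, a violating sequence is kept with probability at least $1/2$. The number kept with span at least $R$ thus has mean at least $pn/2$, and it is at most $n$. So it is at least $pn/4$ with probability at least $p/4$. $\square$

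**Lemma A.2** (Gaussian hashing [5]). *The family $\mathcal P(\rho)$ can be built whp in time $\tilde O(nN)$.*

*Proof.* Hash $x$ to $\lfloor(\langle g,v_x\rangle+\xi)/\omega\rfloor$, where $g\sim\gamma$, $\omega=\lambda\rho/2$ and $\xi$ is uniform in $[0,\omega)$. A pair within distance $\rho$ is separated with probability at most $2/\lambda$. A pair beyond distance $\lambda\rho$ collides with probability at most $1/2$.

Define a partition by $\lceil10\log_2n\rceil$ independent hashes. The first kind of pair then shares a cell with probability at least $n^{-44/\lambda}$, and the second with probability at most $n^{-10}$. Take $N$ independent partitions and apply a union bound. $\square$

**Lemma A.3.** *In a connected unweighted undirected graph, the task of finding a cut of expansion below $\alpha$, or showing that all cuts have expansion $\Omega(\alpha/\sqrt{\log n})$, reduces in linear time to the terminal problem of Section 4.3 with parameter at least $1/10$.*

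*Proof.* If $\alpha\ge1$, take $X=V$. Otherwise let $q=\lceil1/\alpha\rceil$. If $n<2q$, every cut has expansion at least $\alpha/2$, so assume $n\ge2q$.

List the vertices in depth-first order of a spanning tree. Cut the list into an even number of consecutive blocks of size $q$, leaving fewer than $2q$ vertices over. Let $X$ contain one vertex from each block.

The depth-first tour uses each edge at most twice, so a cut $S$ splits at most $2e(S)$ blocks. Since $e(S)\ge1$,
$$\big|\min\{|S|,|\bar S|\}-q\,m_X(S)\big|\le4q\,e(S).$$
Solve the terminal problem with parameter $1/10$. A returned cut has expansion at most $1/(6q)<\alpha$. Otherwise every cut has $\min\{|S|,|\bar S|\}=O(q\sqrt{\log n})\,e(S)$. $\square$
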